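\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\nb}{\textup{nb}}

\title{L-space satellite knots with arbitrary patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a non-trivial knot in $S^3$ and let $P$ be any pattern of winding number at least two. We prove that the satellite $P(K)$ is an L-space knot if and only if $K$, $P$, and the once-twisted pattern are L-space knots and the two-variable Alexander polynomial of $P$ satisfies two explicit systems of inequalities, which involve $K$ only through its genus. This extends the theorem of Hom, Lidman, and Vafaee from Berge-Gabai knots to all patterns, and answers a question of Hom. We also show that the pattern of such an L-space satellite is a strongly quasipositive braid, and remains one after $2g(K)-1$ full twists are removed.
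\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A rational homology sphere $Y$ is an \emph{L-space} if its Heegaard Floer homology $\widehat{HF}(Y)$, taken here with $\Z/2$ coefficients, has the least possible dimension, namely $|H_1(Y;\Z)|$. A knot in $S^3$ with a positive L-space surgery is an \emph{L-space knot}, and its mirror is a \emph{negative L-space knot}. A link is an \emph{L-space link} if all of its sufficiently large integer surgeries are L-spaces. This paper concerns the problem of deciding when a satellite knot $P(K)$, with pattern $P\subset V=S^1\times D^2$ and non-trivial companion $K$, is an L-space knot.

For cables, the problem was solved by Hedden \cite{Hed09} and Hom \cite{Hom11}. Hom, Lidman, and Vafaee \cite{HLV} solved it for Berge-Gabai patterns, which are the knots in $V$ with a non-trivial solid torus surgery. If such a pattern has winding number $w$, bridge width $b$, and twist number $q$, then $P(K)$ is an L-space knot exactly when $K$ is one and $(b+qw)/w^2\ge 2g(K)-1$. More recently, Santoro and Zhou \cite[Theorem 1.12]{SZ} settled the case of patterns coming from two-bridge links.

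For general patterns, let $P_n$ denote the result of adding $n$ right-handed full twists to $P$. We regard $P_n$ also as a knot in $S^3$ through the standard embedding of $V$, and we write $c$ for the core of the complementary solid torus. Hom \cite[Theorem 1.1]{Hom16} showed that $P(K)$ is an L-space knot provided that $K$ and $P_{-2g(K)}$ are L-space knots, $P_{-n}$ is a negative L-space knot for all large $n$, and $P$ meets some meridian disk of $V$ in exactly $w\geq 2$ points. She observed that these conditions are not necessary, and asked for conditions that are both necessary and sufficient \cite[Question 1.7]{Hom16}. In the other direction, Hanselman, Rasmussen, and Watson \cite{HRW} proved the conjecture from \cite{HLV} that if $P(K)$ is an L-space knot, then so are $K$ and $P$. Baker and Motegi \cite{BM} showed that $P$ must moreover be a closed braid.

We give necessary and sufficient conditions for every pattern. Apart from the core of $V$ and knots lying in a ball, patterns of winding number $0$ or $1$ never produce L-space knots \cite{BM, Krc}. We therefore assume throughout that $P$ has winding number $w\ge 2$. Write the Alexander polynomial of the link $P\cup c$, oriented to have linking number $w$, as
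\[
\Delta(t,x)=\sum_{i\in\Z}a_i(t)\,x^i ,
\]
where $t$ and $x$ are the meridians of $P$ and $c$. By the Torres formula, we may normalize so that $\Delta(1,x)=1+x+\dots+x^{w-1}$. For a Laurent polynomial $f$, we write $f\succeq 0$ if all of its coefficients are non-negative.

\begin{defn}\label{def:AB}
For an integer $N$, consider the following conditions on $P$:
\begin{align}
(1+t+\dots+t^{w-1})\,a_i(t)&\succeq 0 &&\text{for all } i, \tag{A}\\
\frac{t^{Nw}a_i(t)-a_{i+1}(t)}{1-t}&\succeq 0 &&\text{for } 0\le i\le w-2. \tag{B$_N$}
\end{align}
The \emph{threshold} $\theta(P)$ is the supremum of the integers $N$ for which (B$_N$) holds. We call $P$ \emph{two-sided} if, for all large $n$, the knot $P_n$ is an L-space knot and $P_{-n}$ is a negative L-space knot.
\end{defn}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $P$ be a pattern with winding number $w\ge2$, and let $K$ be a non-trivial knot in $S^3$. Then $P(K)$ is an L-space knot if and only if $K$, $P$, and $P_1$ are L-space knots and $P$ satisfies \textup{(A)} and \textup{(B$_{2g(K)-1}$)}.
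\end{thm}

The problem is thus reduced to a finite polynomial computation and to the recognition of three L-space knots, none of which mixes the pattern with the companion. The criterion has two other forms. The last one below makes no mention of polynomials, and it is the sharp version of Hom's theorem.

\begin{thm}\label{thm:forms}
For $P$ and $K$ as above, the following are equivalent.
\begin{enumerate}
\item $P(K)$ is an L-space knot.
\item $K$ is an L-space knot, $P$ is two-sided, and $\theta(P)\ge 2g(K)-1$.
\item $K$ is an L-space knot, $P_{1-2g(K)}\cup c$ is an L-space link, and $P_{-n}$ is a negative L-space knot for all large $n$.
\end{enumerate}
\end{thm}

Here is an outline of the argument. As in \cite{Hom16}, we view $r$-surgery on $P(K)$ as the union of the exterior of $K$ with the manifold $M_r$ obtained by $r$-surgery on $P$ in $V$. By the gluing theorem of \cite{HRRW, HRW}, what matters is whether the arc of slopes $[-\infty,2g(K)-1]$ lies in the interior of the set of L-space slopes of $M_r$. Work of J.~Rasmussen and S.~Rasmussen \cite{RR} expresses that set in terms of the Turaev torsion. (Santoro and Zhou also use the torsions of such fillings, computing them explicitly for two-bridge links.) The two ends of the arc form a basis for the homology of the torus, so the question becomes whether the support of the torsion is preserved by two translations. When $r$ is large and prime to $w$, the polynomials $a_i$ occupy different residue classes of this support, and the two translations give (A) and (B$_{2g(K)-1}$).

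Hom, Lidman, and Vafaee also suggested a converse to their conjecture, for patterns that are suitably embedded and twisted enough, without making either notion precise. We prove such a converse with an explicit amount of twisting. In this range, the knot $P_1$ and condition (B$_N$) drop out of the criterion. Recall that the \emph{band generators} of the braid group $B_w$ are the elements $(\sigma_{j-1}\cdots\sigma_{i+1})\sigma_i(\sigma_{j-1}\cdots\sigma_{i+1})^{-1}$ for $i<j$.

\begin{thm}\label{thm:converse}
Let $P$ be the closure of a product of $k$ band generators of $B_w$ and their inverses, and let $K$ be a non-trivial knot. Suppose that
\[ n\ge 2g(K)-1+\frac{k+1}{w}. \]
Then $P_n(K)$ is an L-space knot if and only if $K$ and $P_n$ are L-space knots and $P$ satisfies \textup{(A)}.
\end{thm}

Condition (A) cannot be traded for positivity of the braid; see Remark~\ref{rmk:positive}.

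The criterion also has a geometric consequence. A braid is \emph{strongly quasipositive} if it is a product of band generators. Put $\delta=\sigma_{w-1}\cdots\sigma_1$, so that $\delta^w$ is the full twist.

\begin{thm}\label{thm:sqp}
If $K$ is non-trivial and $P(K)$ is an L-space knot, then $P$ is the closure of a braid $\delta^{(2g(K)-1)w}\beta$ with $\beta$ strongly quasipositive.
\end{thm}

In particular, $P$ is itself a strongly quasipositive braid. This answers the second part of \cite[Question 1.8]{Hom16}; the first part was answered in \cite{BM}. The cable pattern $\delta^{(2g(K)-1)w+1}$ shows that the number of full twists is optimal.

For specific patterns, the threshold is easy to compute. The first example shows how the theorem of \cite{HLV} is contained in Theorem~\ref{thm:main}. Satellites with these patterns were also studied in \cite{Hom16, Nie}.

\begin{cor}\label{cor:onebridge}
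Suppose that the knot $P$ is the closure of $(\sigma_b\cdots\sigma_1)\delta^q$, where $0\le b\le w-2$. Then $\theta(P)=\lfloor q/w\rfloor$. For $K$ non-trivial, $P(K)$ is an L-space knot if and only if $K$ is an L-space knot and $(b+qw)/w^2\ge 2g(K)-1$.
\end{cor}

\begin{prop}\label{prop:small}
\begin{enumerate}
\item The two-sided patterns with $w\le 3$ are the torus knots and the closures of $\delta^{3n}\sigma_1\sigma_2^{-1}$, $n\in\Z$. The latter have threshold $n-1$.
\item For every odd $k$ and every $n$, the closure of $\delta^{4n}\sigma_1\sigma_2^k\sigma_3^{-1}\in B_4$ is two-sided, with threshold $n+\min\{-1,\lfloor (k-3)/4\rfloor\}$.
\end{enumerate}
\end{prop}

The pattern $\sigma_1\sigma_2^{-1}$ is among those treated in \cite{SZ}. The family in (2) was suggested by the $4$-braids of Baker and Kegel \cite{BK}.

We do not give a list of all two-sided patterns, and we have not been able to settle the following two questions. The first sharpens the remaining part of \cite[Question 1.8]{Hom16}.

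\begin{question}
Can $\beta$ in Theorem~\ref{thm:sqp} always be taken to be a positive braid? If $P$ is a closed braid, can the hypothesis on $P_1$ always be omitted from Theorem~\ref{thm:main}?
\end{question}

\section{The main result}\label{sec:main}

\subsection{Patterns and their Alexander polynomials}\label{subsec:patterns}
Let $\hV$ be the exterior of $P$ in $V$; it is also the exterior of $P\cup c$ in $S^3$. On $T=\partial V$ we use the basis $m=\{*\}\times\partial D^2$, $\ell=S^1\times\{*\}$, and the class $am+b\ell$ has slope $a/b$. On $\partial\nb(P)$ we use the meridian $\mu$ and the Seifert longitude $\lambda$. The group $H_1(\hV)$ is freely generated by $t=[\mu]$ and $x=[\ell]$, and we have $[m]=t^w$ and $[\lambda]=x^w$.

The link $P_n\cup c$ has the same exterior, with $\ell$ replaced by $\ell-nm$ and $\lambda$ by $\lambda-nw^2\mu$. Passing from $P$ to $P_n$ therefore multiplies $a_i$ by $t^{nwi}$. Hence (A) is unaffected by twisting, and $\theta(P_n)=\theta(P)+n$.

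Suppose that $P$ is the closure of a braid $\beta$ with exponent sum $e$. Then
\begin{equation}\label{eq:burau}
\Delta(t,x)=\det\big(I-x\,\psi(\beta)\big),
\end{equation}
where $\psi$ is the reduced Burau representation, with $\det\psi(\sigma_i)=-t$ \cite{Mor}. In this case $a_i=0$ unless $0\le i\le w-1$, and we have $a_0=1$ and $a_{w-1}=t^e$. The symmetry of $\Delta$ reads $a_{w-1-i}(t)=t^ea_i(t^{-1})$.

For any pattern, let $f_i(t)=a_i(t)/(1-t)$, expanded in increasing powers of $t$, and let $A_i\subset\Z$ be the support of $f_i$.

\begin{lemma}\label{lem:sets}
Condition \textup{(A)} holds if and only if $a_i=0$ for $i\notin[0,w-1]$, every coefficient of every $f_i$ is $0$ or $1$, and $A_i+w\subset A_i$ for all $i$. In that case, \textup{(B$_N$)} is equivalent to
\[ A_{i+1}\subset A_i+Nw \quad\text{for } 0\le i\le w-2, \]
the threshold is finite, and \textup{(B$_N$)} holds exactly when $N\le\theta(P)$.
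\end{lemma}

\begin{proof}
The polynomial in (A) is $(1-t^w)f_i$. So (A) says that the coefficients of $f_i$ are non-decreasing along each residue class modulo $w$. These coefficients vanish in very negative degrees. In large degrees they equal $a_i(1)$, which is $1$ for $0\le i\le w-1$ and $0$ otherwise. This proves the first statement. The polynomial in (B$_N$) is $t^{Nw}f_i-f_{i+1}$. The remaining statements follow because, for $0\le i\le w-1$, the set $A_i$ is bounded below, contains all large integers, and is preserved by adding $w$.
\end{proof}

\subsection{Surgery on $P(K)$}\label{subsec:surgery}
For $r\in\Z$, let $M_r$ be the result of filling $\hV$ along $r\mu+\lambda$, and let $M_r(s)$ be its filling along the slope $s$ on $T$. Writing $X_K$ for the exterior of $K$, we have
\begin{equation}\label{eq:fill}
M_r(-n)\cong S^3_{r+nw^2}(P_n),\qquad S^3_r(P(K))\cong X_K\cup_T M_r ,
\end{equation}
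where $m$ and $\ell$ are glued to the meridian and longitude of $K$. The rational longitude of $M_r$ has slope $r/w^2$.

Suppose that $r$ is prime to $w$. Then $H_1(M_r)\cong\Z$, with $\mu\mapsto w$ and $\ell\mapsto -r$, so the map $\iota\colon H_1(T)\to H_1(M_r)$ is
\[ \iota(am+b\ell)=aw^2-br. \]
The core of the filling solid torus is homologous to $\pm\mu$. By the surgery formula for the Turaev torsion \cite{Tur}, we have, up to a unit,
\begin{equation}\label{eq:torsion}
\tau(M_r)=\frac{\Delta(u^w,u^{-r})}{1-u^w}=\sum_i u^{-ri}f_i(u^w).
\end{equation}

\subsection{Input from Heegaard Floer theory}\label{subsec:input}
Let $M$ be a compact, oriented three-manifold with torus boundary. Let $\cL(M)$ be the set of slopes along which $M$ fills to an L-space, and let $\cL^\circ(M)$ be its interior. We call $M$ \emph{Floer simple} if $|\cL(M)|>1$. By \cite[Proposition 1.3]{RR}, this holds if and only if the core of some rational homology sphere filling $Y$ of $M$ has knot Floer homology of rank $|H_1(Y)|$. If $K$ is a non-trivial L-space knot, then $\cL(X_K)=[2g(K)-1,\infty]$ \cite[Proposition 9.6]{OS11}.

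When $b_1(M)=1$, let $\|M\|$ be the Thurston norm of a generator of $H_2(M,\partial M)$. Let $\overline\tau(M)$ be the image of the torsion under the projection $H_1(M)\to\Z$, expanded in increasing powers of $u$. The \emph{breadth} of a Laurent polynomial is the difference between its top and bottom degrees.

\begin{thm}[{\cite[Proposition 1.4, Theorem 1.6, and Section 2.1]{RR}}]\label{thm:RR}
Let $M$ be Floer simple.
\begin{enumerate}
\item Any two slopes in $\cL(M)$ bound an arc contained in $\cL(M)$, namely the arc that misses the rational longitude.
\item Suppose that $H_1(M)\cong\Z$. Then every coefficient of $\tau(M)$ is $0$ or $1$, and its support $S$ contains every integer greater than $\min S+\|M\|$. Let
\[ D=\{h-h' : h\notin S,\ h'\in S,\ h>h'\}, \]
and let $\Sigma$ be the set of slopes of the classes $v\in H_1(\partial M)$ with $\iota(v)\in D$. If $D$ is empty, then $\cL(M)$ consists of all slopes but the longitude. Otherwise, $\cL(M)$ is a closed arc whose endpoints are consecutive elements of $\Sigma$.
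\item If $\partial M$ is incompressible, then $\|M\|+1$ is the breadth of $(1-u)\overline\tau(M)$.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 4]{HRRW}, \cite[Theorem 1.14]{HRW}}]\label{thm:glue}
Let $Y=M\cup M'$ be a union along a torus. If every slope lies in $\cL^\circ(M)$ or in $\cL^\circ(M')$, then $Y$ is an L-space. The converse holds if $M$ and $M'$ have incompressible boundary.
\end{thm}

We also use the following known restrictions. Part (1) is \cite[Proposition 3.3]{Hom16}, whose hypothesis is supplied by Theorem~\ref{thm:glue}. Parts (2) and (3) follow from \cite[Theorems 1.8 and 1.9]{BM}, since L-space knots are tight fibered.

\begin{thm}\label{thm:known}
\begin{enumerate}
\item If $K$ is non-trivial and $P(K)$ is an L-space knot, then $K$ is an L-space knot and $P$ is two-sided.
\item A two-sided pattern is a closed braid.
\item If $P_{-n}$ is a negative L-space knot for all large $n$, then some meridian disk of $V$ meets $P$ in exactly $w$ points.
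\end{enumerate}
\end{thm}

The following consequence of Theorem~\ref{thm:RR} is the form in which we apply it.

\begin{lemma}\label{lem:cone}
Let $M$ be Floer simple with $H_1(M)\cong\Z$, and let $S$ be the support of $\tau(M)$. Let $v_1,v_2$ be a basis for $H_1(\partial M)$ with $\iota(v_1),\iota(v_2)>0$, and let $I$ be the closed arc of slopes of their non-negative combinations. Suppose that $I$ meets $\cL(M)$. Then $I\subset\cL^\circ(M)$ if and only if
\[ S+\iota(v_1)\subset S\quad\text{and}\quad S+\iota(v_2)\subset S. \]
\end{lemma}

\begin{proof}
A positive integer $d$ lies outside $D$ exactly when $S+d\subset S$. If one of the two inclusions fails, then an endpoint of $I$ belongs to $\Sigma$, and hence does not belong to $\cL^\circ(M)$.

Conversely, suppose that both inclusions hold. A class $v$ with slope in $I$ and $\iota(v)>0$ is a non-negative \emph{integer} combination of $v_1$ and $v_2$. Thus $S+\iota(v)\subset S$, and $\iota(v)\notin D$. It follows that $I$ misses $\Sigma$. It also misses the longitude. Since $I$ is an arc that meets $\cL(M)$ and contains no boundary point of $\cL(M)$, it lies in $\cL^\circ(M)$.
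\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:forms}}
For an integer $N$, let $[-\infty,N]$ be the arc consisting of $\infty$ and all slopes $s\le N$. We will study the condition
\begin{equation}
[-\infty,N]\subset\cL^\circ(M_r)\quad\text{for all sufficiently large $r$ prime to $w$.}\tag{L$_N$}
\end{equation}

\begin{lemma}\label{lem:key}
Suppose that $a_i=0$ for $i\notin[0,w-1]$. Suppose also that, for all large $r$ prime to $w$, the manifold $M_r$ is Floer simple and $\cL(M_r)$ meets $[-\infty,N]$. Then \textup{(L$_N$)} holds if and only if \textup{(A)} and \textup{(B$_N$)} hold.
\end{lemma}

\begin{proof}
Let $r$ be large and prime to $w$. The $w$ summands in \eqref{eq:torsion} are supported in distinct residue classes modulo $w$. By Theorem~\ref{thm:RR}(2), each $f_i$ therefore has coefficients $0$ and $1$, and
\[ S=\bigsqcup_{i=0}^{w-1}\,(wA_i-ri). \]
We apply Lemma~\ref{lem:cone} to the basis $v_1=m$, $v_2=-(Nm+\ell)$. The corresponding arc is $[-\infty,N]$, and we have $\iota(v_1)=w^2$ and $\iota(v_2)=r-Nw^2>0$.

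Translation by $w^2$ sends $wy-ri$ to $w(y+w)-ri$. It preserves $S$ exactly when $A_i+w\subset A_i$ for all $i$. By Lemma~\ref{lem:sets}, this is (A).

Translation by $r-Nw^2$ acts by
\begin{align*}
wy-r(i+1)&\longmapsto w(y-Nw)-ri &&\text{for } 0\le i\le w-2,\\
wy&\longmapsto w(y-Nw+r)-r(w-1).
\end{align*}
Since $A_0$ is bounded below and $A_{w-1}$ contains all large integers, the second line carries $wA_0$ into $S$ once $r$ is large. The first line carries the rest of $S$ into $S$ exactly when $A_{i+1}-Nw\subset A_i$ for $0\le i\le w-2$. This is (B$_N$).
\end{proof}

\begin{lemma}\label{lem:negative}
Suppose that $P_{-n}$ is a negative L-space knot for all large $n$. Let $s\in\mathbb{Q}$ be a slope such that $M_r(s)$ is an L-space for all large $r$. Then \textup{(L$_N$)} holds for every integer $N<s$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:known}(3), $P$ has a diagram in which the twisting takes place on $w$ coherently oriented strands. Each full twist adds $w(w-1)$ crossings and no Seifert circles, so $2g(P_{-n})\le nw(w-1)+C$ for some constant $C$. Fix a large $r$ with $r>sw^2$. For $n$ large we have $r-nw^2\le -2g(P_{-n})-1$, so $M_r(n)\cong S^3_{r-nw^2}(P_{-n})$ is an L-space. The longitude $r/w^2$ lies between $s$ and $n$. By Theorem~\ref{thm:RR}(1), the set $\cL(M_r)$ contains $[n,\infty]\cup[-\infty,s]$.
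\end{proof}

\begin{prop}\label{prop:equiv}
Every two-sided pattern satisfies \textup{(A)}. For any pattern $P$ and any $N\in\Z$, the following are equivalent.
\begin{enumerate}
\item[(i)] \textup{(L$_N$)} holds.
\item[(ii)] \textup{(A)} and \textup{(B$_N$)} hold, and $P_n$ is an L-space knot for two values of $n$, at least one of which satisfies $n\ge -N$.
\item[(iii)] $P$ is two-sided and $\theta(P)\ge N$.
\item[(iv)] $P_{-N}\cup c$ is an L-space link, and $P_{-n}$ is a negative L-space knot for all large $n$.
\end{enumerate}
When they hold, $P_n$ is an L-space knot for every $n\ge -N$.
\end{prop}

\begin{proof}
Assume (i). For $n\ge-N$, take $r$ large in \eqref{eq:fill} to see that $P_n$ is an L-space knot. Now fix a large $r>(N+1)w^2$ that is prime to $w$. Since $\infty\in\cL^\circ(M_r)$, the manifold $M_r(n)\cong S^3_{r-nw^2}(P_{-n})$ is an L-space for all large $n$. Hence $P_{-n}$ is a negative L-space knot for all large $n$. So $P$ is two-sided, and it is a closed braid by Theorem~\ref{thm:known}(2). Lemma~\ref{lem:key} now applies and gives (A) and (B$_N$). This proves (ii), (iii), and the final assertion.

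To obtain (iv), keep $r$ fixed. Since $N\in\cL^\circ(M_r)$, the manifold $M_r(N+1/k)$ is an L-space for all large integers $k$. Fill $\hV$ along the slope $N+1/k$ on $T$ only. The result has rational longitude $w^2(N+1/k)<r$. Its $r$-filling is an L-space, and its $\infty$-filling is a lens space. By Theorem~\ref{thm:RR}(1), $M_{r'}(N+1/k)$ is an L-space for every $r'\ge r$. This manifold is $(r'-Nw^2,k)$-surgery on $P_{-N}\cup c$, so (iv) holds.

Next, (iv) implies (i) by Lemma~\ref{lem:negative}, applied with $s=N+1/k$ for one large $k$.

Assume (ii). By \eqref{eq:fill}, for large $r$ the manifold $M_r$ has two L-space slopes, one of which lies in $[-\infty,N]$. By Lemma~\ref{lem:sets}, $a_i=0$ for $i\notin[0,w-1]$. Thus Lemma~\ref{lem:key} gives (i).

Finally, let $P$ be two-sided, and choose $n$ so that $P_n$ is an L-space knot. Lemma~\ref{lem:negative}, with $s=-n$, gives (L$_{-n-1}$). By the first paragraph, (A) holds. If also $\theta(P)\ge N$, then (B$_N$) holds by Lemma~\ref{lem:sets}. So (iii) implies (ii).
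\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:main} and~\ref{thm:forms}]
Put $N=2g(K)-1\geq 1$. We claim that $P(K)$ is an L-space knot if and only if $K$ is an L-space knot and (L$_N$) holds.

$(\Leftarrow)$ We have $\cL^\circ(X_K)=(N,\infty)$, and the complement of this arc is $[-\infty,N]$. By Theorem~\ref{thm:glue} and \eqref{eq:fill}, $S^3_r(P(K))$ is an L-space for all large $r$ prime to $w$.

$(\Rightarrow)$ By Theorem~\ref{thm:known}, $K$ is an L-space knot and $P$ is a closed braid, say with exponent sum $e$. Let $r$ be large and prime to $w$. By \eqref{eq:burau} and \eqref{eq:torsion}, the polynomial $(1-u)\tau(M_r)$ has breadth $(w-1)(r-1)-we>0$. If $\partial M_r$ were compressible, then $M_r$ would be the connected sum of a solid torus and a homology sphere, and this breadth would be zero. So $M_r$ and $X_K$ both have incompressible boundary. Since $S^3_r(P(K))$ is an L-space, Theorem~\ref{thm:glue} gives $[-\infty,N]\subset\cL^\circ(M_r)$. This proves the claim.

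Theorem~\ref{thm:forms} now follows from the equivalence of (i), (iii), and (iv) in Proposition~\ref{prop:equiv}. Theorem~\ref{thm:main} follows from the equivalence of (i) and (ii), using $n=0,1$, together with the final assertion of that proposition.
\end{proof}

\section{Proofs of Theorems~\ref{thm:converse} and~\ref{thm:sqp}}\label{sec:further}

In this section $P$ is a closed braid. Let $\phi_t,\phi_x\in H^1(\hV)$ be the basis dual to $t,x$, and write $\|\cdot\|$ for the Thurston norm on $H^1(\hV)$. The manifold $\hV$ is irreducible, has incompressible boundary, and fibers over the circle. The fiber is a disk with $w$ holes, dual to $\phi_x$.

\subsection{Highly twisted braids}
We need a way to detect Floer simplicity from a single filling. The following observation goes back to Rasmussen \cite{Ras}; see also \cite{Hed11}. We include the short proof.

\begin{lemma}\label{lem:smallgenus}
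Suppose that $H_1(M)\cong\Z$ and that some filling $Y$ of $M$ is an L-space with $|H_1(Y)|>\|M\|$. Then $M$ is Floer simple.
\end{lemma}

\begin{proof}
Let $p=|H_1(Y)|$. The knot Floer homology of the core of the filling is graded by an affine copy of $H_1(M)$, and its extreme gradings differ by at most $\|M\|+p<2p$ \cite{Ni}. Each Spin$^c$ structure on $Y$ corresponds to a residue class of gradings modulo $p$. In that Spin$^c$ structure the homology is therefore a sum $C^+\oplus C^-$ of two adjacent Alexander gradings, where we allow one summand to vanish.

In a reduced model for the knot Floer complex, the vertical and horizontal differentials are maps $d_v\colon C^+\to C^-$ and $d_h\colon C^-\to C^+$. The relation $\partial^2=0$ gives $d_hd_v=0$ and $d_vd_h=0$. Since $Y$ is an L-space, each of $d_v$ and $d_h$ has one-dimensional homology. Hence the two summands have dimensions $\rho+1$ and $\rho$ for some $\rho\geq0$, and both maps have rank $\rho$. The composition from the larger summand to itself is a surjection followed by an injection, so it has rank $\rho$. Thus $\rho=0$, and the knot Floer homology has total rank $p$.
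\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
The conditions are necessary by Theorem~\ref{thm:main}, since (A) is unaffected by twisting. For sufficiency, put $N=2g(K)-1$, and let $M=M_1$ be the result of $1$-surgery on the untwisted pattern $P$.

The given braid word provides a Seifert surface for $P$ made of $w$ disks and $k$ bands, which meets $c$ in $w$ points. Hence $\|\phi_t\|\le k$. Also $\|\phi_x\|=w-1$. A generator of $H^1(M)$ restricts to $w\phi_t-\phi_x$, so
\[ \|M\|\le wk+w-1<w(k+1)\le (n-N)w^2. \]
The same construction gives $2g(P_n)-1\le k-w+nw(w-1)<nw^2$. Therefore $M(-n)\cong S^3_{1+nw^2}(P_n)$ is an L-space. Its first homology has order $1+nw^2>\|M\|$, so $M$ is Floer simple by Lemma~\ref{lem:smallgenus}.

We apply Lemma~\ref{lem:cone} to the basis $v_1=m$, $v_2=-((N-n)m+\ell)$. Its arc $[-\infty,N-n]$ contains the L-space slope $-n$. By \eqref{eq:torsion} and (A), the polynomial $(1-u^{w^2})\tau(M)$ has non-negative coefficients, so $S+\iota(v_1)\subset S$. Since $\iota(v_2)=1+(n-N)w^2>\|M\|$, Theorem~\ref{thm:RR}(2) gives $S+\iota(v_2)\subset S$. Thus $[-\infty,N-n]\subset\cL^\circ(M)$.

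In the coordinates belonging to $P_n$, the manifold $M$ is $(1+nw^2)$-surgery on the pattern, and this arc is $[-\infty,N]$. By Theorem~\ref{thm:glue}, $S^3_{1+nw^2}(P_n(K))$ is an L-space.
\end{proof}

\subsection{Strong quasipositivity}
If $P(K)$ is an L-space knot, then $P$ satisfies (L$_{2g(K)-1}$), so $P_{1-2g(K)}$ satisfies (L$_0$). It therefore suffices to prove that a closed braid satisfying (L$_0$) is the closure of a strongly quasipositive braid. We first bound the Thurston norm. To do so, we glue on a twisted $I$-bundle over the Klein bottle, a device used for slope detection in \cite{BC, RR}.

\begin{lemma}\label{lem:norm}
Let $P$ be the closure of a braid with exponent sum $e$. If $P$ satisfies \textup{(L$_0$)}, then $\|\phi_t\|\le e$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:equiv}, conditions (A) and (B$_0$) hold. Thus
\[ [0,\infty)\cap\Z=A_0\supset A_1\supset\dots\supset A_{w-1}=[e,\infty)\cap\Z. \]
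It follows that each $a_i=(1-t)f_i$ is supported in degrees between $0$ and $e$. So the breadth $d$ of $\Delta(t,1)$ is at most $e$. We will show that $\|\phi_t\|\le d$.

Let $W$ be the orientable twisted $I$-bundle over the Klein bottle. Every filling of $W$ other than the longitudinal one is an L-space \cite{BGW}. Form $Z=\hV\cup_T W$ by gluing the rational longitude of $W$ to $\ell$. For large $r$ prime to $w$, the slope of $\ell$ lies in $\cL^\circ(M_r)$, so $Z(r)=M_r\cup_T W$ is an L-space by Theorem~\ref{thm:glue}. Hence $Z$ is Floer simple. It is also irreducible, and both $T$ and $\partial Z$ are incompressible in it.

A generator of $H^1(Z)$ vanishes on $\ell$, so it restricts to $\kappa\phi_t$ on $\hV$. We have $\kappa\neq 0$, since a class that vanishes on $\partial W$ vanishes on $W$; take $\kappa>0$. On $W$, the generator restricts to $j$ times a generator of $H^1(W)$, for some $j>0$. The Klein bottle is the mapping torus of a reflection of the circle, so $\overline\tau(W)=(1+u)/(1-u)$. Torsion is multiplicative under gluing along $T$ \cite{Tur}, which gives, up to a unit,
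\[ \overline\tau(Z)=\Delta(u^\kappa,1)\,\frac{1+u^j}{1-u^j}. \]
By Theorem~\ref{thm:RR}(3), $\|Z\|=\kappa d$.

Isotope an incompressible norm-minimizing surface in $Z$ so that it meets $T$ in essential curves. Cutting along $T$ produces no disks, and the part in $\hV$ is dual to $\kappa\phi_t$. Therefore $\kappa\|\phi_t\|\le\|Z\|=\kappa d$.
\end{proof}

What remains is a standard braid foliation argument, in the manner of Bennequin \cite{Ben} and Birman and Menasco \cite{BiM}.

\begin{proof}[Proof of Theorem~\ref{thm:sqp}]
As explained above, we may suppose that $P$ is the closure of a braid $\beta$ and satisfies (L$_0$). Let $e$ be the exponent sum of $\beta$. Choose an incompressible norm-minimizing surface $F\subset\hV$ dual to $\phi_t$, with no closed components and with coherently oriented essential boundary on each torus. Then $\partial F$ consists of one copy of $\lambda$ and $w$ parallel copies of $\ell$, and $-\chi(F)\le e$ by Lemma~\ref{lem:norm}.

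We may take $\partial F$ to be transverse to the fibers of $\hV$. By the Roussarie-Thurston theorem \cite[Theorem 4]{Thu}, we may isotope $F$ so that all of its tangencies with the fibers are saddles. There are then exactly $-\chi(F)$ of them, and we arrange that they lie in distinct fibers.

In a fiber containing no saddle, $\partial F$ meets the outer boundary in $w$ points, all of the same sign. It meets each inner boundary component once, with the opposite sign. So $F$ meets this fiber in $w$ arcs, which join the outer boundary to the $w$ holes, together with some circles. The arcs cut the fiber into a disk, so the circles are inessential.

Regard the holes as punctures, and follow the isotopy class of the arc system once around the fibration. A saddle that creates or involves a circle does not change this class. Any other saddle joins two distinct arcs and exchanges their inner endpoints. Its effect is that of a positive or negative half twist along an arc that joins the two punctures and is otherwise disjoint from the system. If the system is identified with the standard one, this half twist is a band generator or its inverse.

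The outer endpoints of the arcs travel along copies of $\ell$, so the total change in the system is given by the monodromy $\beta$. Thus $\beta$ is conjugate to a product of at most $e$ band generators and their inverses. Since its exponent sum is $e$, no inverses occur.
\end{proof}

\section{Proofs of Corollary~\ref{cor:onebridge} and Proposition~\ref{prop:small}}\label{sec:examples}

\subsection{One-bridge braids}

\begin{proof}[Proof of Corollary~\ref{cor:onebridge}]
Let $\Lambda=\Z[t^{\pm1}]$. In the unreduced Burau representation on $\Lambda^w$, the generator $\sigma_i$ sends $v_i\mapsto(1-t)v_i+tv_{i+1}$ and $v_{i+1}\mapsto v_i$, and fixes the other basis vectors. The sum of coordinates $\varepsilon$ is invariant, and $\psi$ is the restriction to $\ker\varepsilon$. With words acting from left to right, $\sigma_b\cdots\sigma_1$ acts by the map $\Theta$ given by
\[ v_j\mapsto tv_{j+1}+(1-t)v_1\quad(j\le b),\qquad v_{b+1}\mapsto v_1,\qquad v_j\mapsto v_j\quad(j>b+1). \]
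Taking $b=w-1$ in this formula shows that $\delta$ acts on $\ker\varepsilon$ as $tR$, where $R$ is the cyclic shift $v_j\mapsto v_{j+1}$. Put $B=\Theta\circ(tR)^q$. On $\ker\varepsilon$ this is conjugate to the action of our braid, and $\varepsilon\circ B=t^q\varepsilon$. By \eqref{eq:burau},
\[ \det(I-xB)=(1-xt^q)\,\Delta(t,x). \]

Write $B=B'+B''$, where $B''$ has image in $\Lambda v_1$ and $B'$ is a monomial matrix with $b$ entries equal to $t^{q+1}$ and $w-b$ entries equal to $t^q$. The permutation underlying $B'$ is a $w$-cycle, because $P$ is a knot. So the vectors $z_j=(B')^jv_1$, for $0\le j\le w-1$, form a basis. We have $\varepsilon(z_j)=t^{c_j}$, where $c_0=0$ and $c_{j+1}-c_j\in\{q,q+1\}$. At most $b\le w-2$ of these $w-1$ differences equal $q+1$.

In this basis, $Bz_j=z_{j+1}+\kappa_jz_0$ for $j\le w-2$, and $Bz_{w-1}=\kappa_{w-1}z_0$. Applying $\varepsilon$ gives $\kappa_j=t^{q+c_j}-t^{c_{j+1}}$ for $j\le w-2$, and $\kappa_{w-1}=t^{q+c_{w-1}}$. Hence
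\[ \det(I-xB)=1-\sum_{j=0}^{w-1}\kappa_jx^{j+1}=(1-xt^q)\sum_{j=0}^{w-1}t^{c_j}x^j , \]
and so $a_j=t^{c_j}$. Thus (A) holds. Condition (B$_N$) says that $c_{j+1}-c_j\ge Nw$ for all $j$, that is, $q\ge Nw$. Since $0\le b<w$, this is equivalent to $(b+qw)/w^2\ge N$.

When $q>0$, both $P$ and $P_1$ are positive torus knots or positive $1$-bridge braids, and so are L-space knots \cite{GLV}. The result follows from Theorem~\ref{thm:main}.
\end{proof}

\subsection{Small winding numbers}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
(1) Torus knots are two-sided, and every closed $2$-braid knot is a torus knot. Let $P$ be two-sided with $w=3$. Then $P$ is the closure of a braid $\beta$, and it satisfies (A).

By Lemma~\ref{lem:sets}, $(1-t^3)f_1=t^{p_0}+t^{p_1}+t^{p_2}$ with $p_j\equiv j \pmod 3$. The part of $a_1=(1-t)f_1$ in degrees congruent to $j$ is therefore $(t^{p_j}-t^{p_{j-1}+1})/(1-t^3)$, where the index is read modulo $3$. Its non-zero coefficients all have the same sign.

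On the other hand, for large $n$ the knot $P_n$ is an L-space knot. By \cite{OS05} and the Torres formula, the series
\[ \frac{\Delta_{P_n}(t)}{1-t}=\frac{1+t^{3n}a_1+t^{6n+e}}{1-t^3} \]
has coefficients $0$ and $1$. So the non-zero coefficients of $a_1$ in each residue class are $\pm1$ and alternate in sign, starting with $-1$ in the class of $0$ and with $+1$ in the other two classes.

It follows that $a_1$ has at most one term in each class. Since $a_1(1)=1$, either $a_1$ is a monomial or it has two positive terms and one negative term. In the second case, the symmetry of $\Delta$ gives $a_1=t^y(t^{-d}-1+t^d)$ with $d\ge1$. Then $A_1$ consists of the integers in $[y-d,y)\cup[y+d,\infty)$, and $A_1+3\subset A_1$ forces $d=1$.

In either case, the trace $-a_1(-1)$ of $\psi(\beta)$ at $t=-1$ is $\pm1$ or $\pm3$. Setting $t=-1$ identifies $B_3/\langle\delta^3\rangle$ with $PSL_2(\Z)$. In this group, an element of trace $\pm1$ is conjugate to $\delta^{\pm1}$, and an element of trace $\pm3$ is conjugate to $\sigma_1\sigma_2^{-1}$. So $P$ is on our list.

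Conversely, let $P$ be the closure of $\sigma_1\sigma_2^{-1}$. Then $a_0=a_2=1$ and $a_1=t^{-1}-1+t$, so (A) holds and $\theta(P)=-1$. The knot $P$ is trivial. The braid $\delta^3\sigma_1\sigma_2^{-1}$ is conjugate to $\sigma_1^5\sigma_2$, so $P_1$ is the torus knot $T_{2,5}$. By Proposition~\ref{prop:equiv} with $N=-1$, the pattern $P$ is two-sided.

(2) It suffices to treat $n=0$. Let $P$ be the closure of $\gamma_k=\sigma_1\sigma_2^k\sigma_3^{-1}$. In a suitable basis,
\[
\psi(\sigma_3^{-1}\sigma_1)=\begin{pmatrix}-t&1&0\\0&1&0\\0&1&-t^{-1}\end{pmatrix},\qquad
\psi(\sigma_2^k)=\begin{pmatrix}1&0&0\\ th&(-t)^k&h\\0&0&1\end{pmatrix},\qquad h=\frac{1-(-t)^k}{1+t}.
\]
The product of these matrices has trace $1-t-t^{-1}$. Together with the symmetry of $\Delta$, this gives
\[ a_0=1,\qquad a_1=t^{-1}-1+t,\qquad a_2=t^k(t^{-1}-1+t),\qquad a_3=t^k. \]
So $A_1=\{-1,1,2,3,\dots\}$ and $A_2=A_1+k$, and (A) holds. Each of the inclusions $A_1\subset A_0+4N$ and $A_3\subset A_2+4N$ is equivalent to $N\le-1$. As $k$ is odd, the inclusion $A_2\subset A_1+4N$ is equivalent to $k-4N\ge3$. This gives the stated threshold.

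The mirror of $\gamma_k$ is conjugate to $\gamma_{-k}$, and mirroring preserves two-sidedness. We may thus assume that $k\ge1$, so that $\theta(P)=-1$. The knot $P$ is $T_{2,k}$. Since $\delta^4=(\sigma_2\sigma_1)^3\sigma_3\sigma_2\sigma_1^2\sigma_2\sigma_3$ is central, we have
\begin{equation}\label{eq:word}
\delta^4\gamma_k=\sigma_1\sigma_2^k\,(\sigma_2\sigma_1)^3\,\sigma_3\sigma_2\sigma_1^2\sigma_2 .
\end{equation}
This destabilizes to the $3$-braid $(\sigma_2\sigma_1)^5\sigma_2^{k+1}$. Its closure $P_1$ is the pretzel knot $P(-2,3,k+6)$, which is an L-space knot \cite{OS05, Vaf}. By Proposition~\ref{prop:equiv} with $N=-1$, the pattern $P$ is two-sided.
\end{proof}

\begin{rmk}\label{rmk:positive}
Neither (A) nor (B$_N$) can be replaced by a positivity condition on the braid.

For $n\ge0$ and $j\ge2$, the positive $3$-braid $\delta^{3n+2}\sigma_1^{2j}$ contains $n$ full twists and closes to an L-space knot \cite{Vaf}. Its image in $PSL_2(\Z)$ has trace $\pm(2j+1)$, so it is not two-sided. It therefore produces no L-space satellites, however large $n$ is.

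Next, take $k=-3$ in \eqref{eq:word}. Using $(\sigma_2\sigma_1)^3=\sigma_2^2\sigma_1\sigma_2^2\sigma_1$, one finds that $\delta^4\gamma_{-3}$ is conjugate to the positive braid $\sigma_1\sigma_2\sigma_1^2\sigma_2^2\sigma_1\sigma_3\sigma_2$. Hence $\delta^8\gamma_{-3}$ is a two-sided pattern given by a positive braid with a full twist. Its threshold is $0$, so even the satellite of the right-handed trefoil is not an L-space knot. In particular, the converse of Theorem~\ref{thm:sqp} fails for two-sided patterns, although it holds for those in Corollary~\ref{cor:onebridge}.
\end{rmk}

\end{document}
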